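\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\SO}{\mathrm{SO}(3)}
\DeclareMathOperator{\rint}{rint}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Minimizers for elastic crystals]{Existence of energy minimizers for elastic crystals in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether the elastic energy of a crystal attains its infimum when the boundary displacement is prescribed. For martensite with cubic austenite and arbitrary lattice parameters, we show that stress-free deformations exist for all affine data in the relative interior of the rank-one convex hull of the wells. We deduce that, under a growth condition, an energy with the full symmetry of a Bravais lattice has a minimizer for all smooth orientation-preserving data. We also determine which martensitic transformations admit non-affine stress-free deformations with affine boundary values.
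\end{abstract}

\maketitle

\section{Introduction}

The energy density of an elastic crystal is minimized on several wells, which are related by the symmetry of the lattice and are typically rank-one connected. The total energy is then not weakly lower semicontinuous, and minimizing sequences may develop finer and finer microstructure. This does not decide whether a minimizer exists. To determine the boundary conditions for which one does is among the open problems listed by Ball~\cite{ball02}.

Both answers occur. Ball and James~\cite{bj91,bj92} proved non-attainment for two martensitic wells in three dimensions. For two wells in the plane, on the other hand, zero-energy deformations exist for an open set of affine data; see M\"uller and \v Sver\'ak~\cite{ms99} and Dacorogna and Marcellini~\cite{dm99}. For the three wells of the volume-preserving cubic-to-tetragonal transformation, Dolzmann and Kirchheim~\cite{dk03} showed that the identity is a relative interior point of the hull. Conti, Dolzmann and Kirchheim~\cite{cdk07} then obtained zero-energy deformations for affine data near the identity, and theirs is the result closest to ours. The cubic-to-orthorhombic transformation was treated in the geometrically linear theory by R\"uland~\cite{ruland16}. These constructions approach the wells from inside the hull through explicitly computed laminates. The difficulty in extending them is that, in three dimensions, the hull is unknown even for the tetragonal wells.

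A second model, going back to Ericksen~\cite{ericksen77}, retains the whole infinite symmetry group of the lattice. Fonseca~\cite{fonseca88} and Chipot and Kinderlehrer~\cite{ck88} showed that the relaxed energy is then that of a fluid, and in~\cite{ck88} equilibria are described by Young measures. These results identify the infimum of the energy, but they do not provide a deformation attaining it.

In this paper we prove existence in both models without computing a hull. Section~\ref{sec:model} describes the models and the results that we quote, and Section~\ref{sec:results} contains our results. Theorem~\ref{thm:criterion} reduces attainment to a local condition: away from the wells, a small linear transformation should push the hull into its interior. We verify this condition using twinning. The outcome is Theorem~\ref{thm:cubic}, which gives attainment on the entire relative interior of the rank-one convex hull of any compact frame-indifferent set with cubic symmetry and constant determinant. This covers martensite of every symmetry, with no exceptional lattice parameters. In Theorem~\ref{thm:lattice} we deduce that in Ericksen's model the displacement problem has a minimizer for all smooth orientation-preserving data. Finally, Theorem~\ref{thm:dichotomy} treats austenite of any symmetry, and shows that plane strain is the only obstruction to attainment on an open set of affine data.

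\section{Nonlinear elasticity models for crystals}
\label{sec:model}

At a fixed temperature, a deformation $y:\Omega\to\R^3$ of a bounded open set $\Omega\subset\R^3$ has energy
\[
I(y)=\int_\Omega\varphi(Dy)\,dx,
\]
where $\varphi(RF)=\varphi(F)$ for all $R\in\SO$. The two models differ in the material symmetry imposed on $\varphi$.

In the model of martensite~\cite{bj87,bj92}, $\varphi\geq0$ vanishes precisely on
\begin{equation}\label{eq:wells}
K=\SO\,U\,\mathcal P=\bigcup_{i=1}^N\SO\,U_i .
\end{equation}
Here $U=U^T>0$ is the transformation stretch, $\mathcal P\subset\SO$ is the point group of the austenite lattice, and the variants $U_i$ are the distinct matrices $Q^TUQ$, $Q\in\mathcal P$. The point group of every Bravais lattice is generated by half-turns
\[
R_e=-\Id+2e\otimes e,\qquad |e|=1 .
\]
The cubic group $\mathcal P^{24}$ contains nine of these, with axes parallel to $e_i$ and $e_i\pm e_j$. We call a matrix $F$ \textit{attainable} for a set $K$ if, for every bounded open $\Omega$, there is a Lipschitz map $y$ with
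\begin{equation}\label{eq:inclusion}
Dy\in K\ \text{ a.e.~in }\Omega,\qquad y(x)=Fx\ \text{ on }\partial\Omega .
\end{equation}
For the set \eqref{eq:wells}, such a map has zero energy and is therefore a minimizer.

In Ericksen's model $\varphi$ is invariant under all orientation-preserving changes of lattice basis. After a linear change of reference coordinates the lattice is $\Z^3$, and the invariance reads
\begin{equation}\label{eq:lattice}
\varphi(RFM)=\varphi(F)\qquad\text{for all }R\in\SO,\ M\in\mathrm{SL}(3,\Z).
\end{equation}
In this model we take $\varphi$ to be real-valued and continuous on $\{\det F>0\}$. With $m(F)=\min\{|Fk|:k\in\Z^3\setminus\{0\}\}$ denoting the least distance between atoms, we assume that
\begin{equation}\label{eq:growth}
\frac{\varphi(F)}{1+\det F}\to\infty\qquad\text{as}\quad\det F+\frac1{m(F)}\to\infty .
\end{equation}

The determinant is constant on the set \eqref{eq:wells}, and multiplying all matrices by a scalar we may take it to be one. We therefore work in
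\[
\Sigma=\{F\in\R^{3\times3}:\det F=1\}.
\]
Open sets, balls and boundaries of sets of matrices are understood relative to $\Sigma$, and $\rint$ denotes the relative interior. A line through two rank-one connected points of $\Sigma$ lies in $\Sigma$. A real function on an open subset of $\Sigma$ is \textit{rank-one convex} if it is convex on each rank-one segment in that subset. Such a function is continuous. Indeed, it is separately convex in the chart $t\mapsto F(\Id+t_1N_1)\cdots(\Id+t_8N_8)$, where the $N_j$ are rank-one matrices forming a basis of the trace-free matrices.

For compact $K\subset\Sigma$, the \textit{rank-one convex hull} $K^{rc}$ consists of those $F$ for which $h(F)\leq\max_Kh$ for all rank-one convex $h:\R^{3\times3}\to\R$. Using quasiconvex functions instead gives the quasiconvex hull $K^{qc}\supset K^{rc}$. Both hulls are compact subsets of $\Sigma$. Both are \textit{lamination convex}, that is, they contain the segment between any two of their points that are rank-one connected. For an open set $V$, the hull $V^{rc}$ is the union of the hulls of its compact subsets.

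We use the following results from~\cite[Sections 1 and 3]{ms99}. A Lipschitz map is \textit{piecewise affine} if it is affine on each of countably many disjoint open sets covering almost all of its domain.

\begin{theorem}[M\"uller--\v Sver\'ak]\label{thm:ms}
\leavevmode
\begin{itemize}
\item[(a)] If $K\subset\Sigma$ is compact and $h:\Sigma\to\R$ is rank-one convex, then $h\leq\max_Kh$ on $K^{rc}$.
\item[(b)] Let $V\subset\Sigma$ be open and bounded, and let $\Omega$ be a bounded Lipschitz domain. If $y_0\in C^{2,\alpha}(\overline\Omega,\R^3)$, $0<\alpha<1$, and $Dy_0\in V^{rc}$ in $\overline\Omega$, then there is a piecewise affine $y$ with $Dy\in V$ a.e.~and $y=y_0$ on $\partial\Omega$.
\item[(c)] Let $K\subset\Sigma$ be compact. If $V_j\subset\Sigma$ are bounded open sets with $V_j\subset V_{j+1}^{rc}$ and $\sup_{V_j}\dist(\cdot,K)\to0$, then every $F\in V_1$ is attainable for $K$.
\end{itemize}
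\end{theorem}

A sequence as in (c) is called an in-approximation. We shall repeatedly modify a Lipschitz map on disjoint open sets on which it is affine, inserting maps with the same boundary values and uniformly bounded gradients. The modified map is again Lipschitz.

\section{Construction of minimizers}
\label{sec:results}

We begin with a criterion for attainment in which symmetry plays no role, Theorem~\ref{thm:criterion}. Its proof uses a local maximum principle, Lemma~\ref{lem:max}. This is a form of the localization property of rank-one convex hulls due to Kirchheim~\cite{kirchheim03} and Matou\v sek~\cite{matousek01}, and we include a proof adapted to $\Sigma$.\vspace{0.2cm}

\noindent\textbf{Notation.}
\begin{itemize}
\item For a non-empty compact set $K\subset\Sigma$ we write $W=K^{rc}$ and $O=\rint W$.
\item A point $X_0\in W$ is \textit{regular} if there are a neighbourhood $V$ of $X_0$ and matrices $L_j\to\Id$ in $\Sigma$ such that $L_j(W\cap V)\subset O$ for all $j$. Points of $O$ are regular, and regular points belong to $\overline O$.
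\item For $S\subset\Sigma$ we write $\widehat S=\{X^TX:X\in S\}$.
\item A matrix $X\in\Sigma$ is \textit{tetragonal} if $X^TX$ is diagonal and at least two of its diagonal entries are equal.
\end{itemize}

Note that $O$ is lamination convex. Indeed, if $A,B\in O$ are rank-one connected, then for all $L\in\Sigma$ near $\Id$ the segment from $LA$ to $LB$ lies in $W$.

\begin{lemma}\label{lem:max}
Let $B\subset\Sigma$ be open and bounded, with $\overline B\cap K=\emptyset$. Let $h$ be rank-one convex on an open set $V\supset W\cap\overline B$. If $h<0$ on $W\cap\partial B$, then $h\leq0$ on $W\cap B$.
\end{lemma}

\begin{proof}
Choose an open set $V'\supset W\cap\overline B$ with compact closure in $V$, and put $G=V'\cap B$. Then $W\cap G=W\cap B$ and $W\cap\partial G\subset W\cap\partial B$. Hence the compact set $\{X\in\partial G:h(X)\geq0\}$ does not meet $W$. For each of its points there is a non-negative rank-one convex function on $\R^{3\times3}$ which is positive at that point and vanishes on $K$, and so on $W$. A large multiple $\psi$ of a finite sum of such functions satisfies $\psi>h$ on $\partial G$.

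Define $H=\max\{h,\psi\}$ in $G$ and $H=\psi$ in $\Sigma\setminus G$. Since $H=\psi$ near $\partial G$, the function $H$ is locally convex, hence convex, on each rank-one line in $\Sigma$. It vanishes on $K$, so $H\leq0$ on $W$ by Theorem~\ref{thm:ms}(a).
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $K\subset\Sigma$ be compact, and suppose that every point of $\overline O\setminus K$ is regular. Then every $F\in O$ is attainable for $K$.
\end{theorem}

\begin{proof}
For $F\in O$ let $\mathcal A(F,\Omega)$ consist of the piecewise affine maps which equal $Fx$ on $\partial\Omega$ and whose gradient lies a.e.~in some compact subset of $O$. With $g=\dist(\cdot,K)$ and $Q=(0,1)^3$, define
\[
f(F)=\inf\Big\{\int_Qg(Dy)\,dx:\ y\in\mathcal A(F,Q)\Big\},\qquad F\in O .
\]
Then $0\leq f\leq g$. If $y\in\mathcal A(F,Q)$ and $F'\in\Sigma$ is near $F$, then $F'F^{-1}y\in\mathcal A(F',Q)$. It follows that $f$ is upper semicontinuous. Moreover, given $y\in\mathcal A(F,\Omega)$ and $\epsilon>0$, there is $z\in\mathcal A(F,\Omega)$ with
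\begin{equation}\label{eq:improve}
\|z-y\|_\infty<\epsilon,\qquad\int_\Omega g(Dz)\,dx\leq\int_\Omega f(Dy)\,dx+\epsilon .
\end{equation}
To obtain $z$, select finitely many affine pieces of $y$ which cover all but a small part of $\Omega$. Exhaust each by small cubes, and insert in the cubes rescaled copies of a map that nearly realizes the corresponding value of $f$.

Next, $f$ is rank-one convex. Let $A,B\in O$ be rank-one connected and $F=\lambda A+(1-\lambda)B$, $0<\lambda<1$. For small $\delta$, Theorem~\ref{thm:ms}(b) gives $y_\delta\in\mathcal A(F,Q)$ whose gradient is a.e.~within $\delta$ of $A$ or of $B$. The mean gradient is $F$, so the volume of the first set tends to $\lambda$ as $\delta\to0$. By \eqref{eq:improve} and upper semicontinuity,
\[
f(F)\leq\limsup_{\delta\to0}\int_Qf(Dy_\delta)\,dx\leq\lambda f(A)+(1-\lambda)f(B).
\]

We now show that $f=0$. Suppose not, and let $f^*\leq g$ be the upper semicontinuous envelope of $f$ on $\overline O$. Choose $\eta>0$ with $2\eta\max_W|X|^2<\sup f$, and let $X_0$ maximize $f^*(X)+2\eta|X|^2$ on $\overline O$, with maximum value $\mu$. Then $f^*(X_0)>0$, so $X_0\notin K$ and $X_0$ is regular. The function
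\[
h(X)=f(X)+2\eta|X|^2-\eta|X-X_0|^2-\mu
\]
is rank-one convex on $O$, because its quadratic part is convex. It satisfies
\begin{equation}\label{eq:peak}
h(X)\leq-\eta|X-X_0|^2\quad\text{on }O,\qquad\sup_Oh=0 .
\end{equation}
Take $V$ and $L_j$ from the definition of regularity, and a ball $B=B(X_0,r)$ with $\overline B\subset V\setminus K$. Choose $Y\in O$ with $h(Y)>-\eta r^2/4$; by \eqref{eq:peak}, $Y\in B$. The functions
\[
h_j(X)=h(L_jX)+\eta r^2/4
\]
are rank-one convex on the open sets $L_j^{-1}O\supset W\cap\overline B$. For large $j$ we have $|L_jX-X_0|>r/2$ on $\partial B$, and so $h_j<0$ on $W\cap\partial B$. Since $O\cap B$ is open, we also have $L_j^{-1}Y\in W\cap B$ for large $j$. But $h_j(L_j^{-1}Y)>0$, which contradicts Lemma~\ref{lem:max}.

The proof is completed by the Baire category argument of Kirchheim~\cite{kirchheim03}; see also~\cite{dm99,msychev01}. Extend the maps of $\mathcal A(F,\Omega)$ by $Fx$ outside $\Omega$, and let $\mathcal X$ be their closure under uniform convergence. This is a non-empty complete metric space of maps with a common Lipschitz constant. The map $y\mapsto Dy$ from $\mathcal X$ to $L^1(\Omega)$ is a pointwise limit of continuous maps, obtained by mollification. It therefore has a point of continuity $y$. By \eqref{eq:improve} with $f=0$, there are $z_j\in\mathcal A(F,\Omega)$ with $z_j\to y$ uniformly and $\int_\Omega g(Dz_j)\,dx\to0$. Then $Dz_j\to Dy$ in $L^1$, so $y$ solves \eqref{eq:inclusion}.
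\end{proof}

\begin{remark}
The theorem requires no stability of $K^{rc}$ under perturbations of $K$, such as an in-approximation would provide. The use of $L_j$ resembles the local translations by which plurisubharmonic functions are approximated up to the boundary of a domain; see e.g.~\cite{fw89}.
\end{remark}

To verify regularity we use deformations that preserve $W$. A \textit{move} at $X_0\in W$ is a smooth map $\Phi$ from a neighbourhood of $(X_0,0)$ in $\Sigma\times\R$ to $\Sigma$ such that
\[
\Phi(X,0)=X,\qquad\Phi(X,t)\in W\quad\text{whenever }X\in W,\ t\geq0 .
\]
Its \textit{velocity} is the trace-free matrix $\partial_t\Phi(X_0,0)X_0^{-1}$.

\begin{lemma}\label{lem:moves}
A point $X_0\in W$ is regular in each of the following cases:
\begin{itemize}
\item[(i)] the velocities of the moves at $X_0$ span the trace-free matrices;
\item[(ii)] $X_0$ is rank-one connected to a point of $O$.
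\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose eight moves with independent velocities $b_1,\dots,b_8$, and put $b=b_1+\dots+b_8$. Let $\Psi(X,t)$ be the result of applying them to $X$ in succession, with parameters $t=(t_1,\dots,t_8)$. Then $\Psi(X,0)=X$ and $\partial_t\Psi(X_0,0)$ is invertible. By the implicit function theorem there is a smooth function $\tau$ near $(X_0,0)$ with
\[
\Psi(X,\tau(X,s))=e^{sb}X,\qquad\tau(X,0)=0,\qquad\partial_s\tau(X_0,0)=(1,\dots,1).
\]
Thus there are a neighbourhood $V$ of $X_0$ and $s_0>0$ such that, for $X\in V$ and $0<s<s_0$, all components of $\tau(X,s)$ are positive and $\Psi(X,\cdot)$ is a local diffeomorphism at $\tau(X,s)$. If also $X\in W$, then $\Psi(X,t)\in W$ for all $t$ near $\tau(X,s)$. Hence $e^{sb}(W\cap V)\subset O$.

(ii) We have $X_0(\Id+N_0)\in O$ for some trace-free $N_0$ of rank one. If $N=LN_0L^{-1}$ with $L\in\Sigma$ near $\Id$, and $X$ is near $X_0$, then $X(\Id+N)\in O$. By lamination convexity, $X(\Id+tN)$ is a move, with velocity $X_0NX_0^{-1}$. By analyticity in $L$, these velocities have the same span as the whole conjugacy class of $N_0$. That span is a non-zero ideal in the simple Lie algebra of trace-free matrices, so (i) applies.
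\end{proof}

Now suppose that $K=\SO\,K\,\mathcal P$ for a group $\mathcal P\subset\SO$. The sets $W$ and $O$ inherit this invariance, so the rotations $e^{tA}X$, with $A$ skew, are moves. Further moves come from twinning. Let $R_e\in\mathcal P$, and for $X\in\Sigma$ put
\[
C=X^TX,\qquad p=Xe,\qquad q=X^{-T}e,\qquad v_e=e\wedge Ce .
\]
The classical Type I and Type II twins (Mallard's law; see e.g.~\cite{bhattacharya92}) are given by
\begin{equation}\label{eq:twins}
\Phi_e(X,t)=X+2t\Big(\frac{q}{|q|^2}-p\Big)\otimes e,\qquad
\Phi'_e(X,t)=X+2t\,p\otimes\Big(e-\frac{Ce}{|p|^2}\Big).
\end{equation}
Multiplying out, and using $p\cdot q=1$, one finds
\[
\Phi_e(X,1)=R_{q/|q|}XR_e,\qquad\Phi'_e(X,1)=R_{p/|p|}XR_e .
\]
Hence both maps take values in $\Sigma$, and for $0\leq t\leq1$ they preserve $W$ and $O$. In particular they are moves at every point of $W$.

We shall also need the midpoints of these segments. The matrix $\Phi_e(X,\frac12)$ agrees with $X$ on $e^\perp$ and sends $e$ to $q/|q|^2$. The inverse transpose of $\Phi_e'(X,\frac12)$ agrees with $X^{-T}$ on $e^\perp$ and sends $e$ to $p/|p|^2$. Writing $\pi_eC$ and $\pi'_eC$ for the Cauchy--Green tensors of the two midpoints, we see that both have $e$ as an eigenvector and that, as quadratic forms,
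\begin{equation}\label{eq:midpoints}
(\pi_eC)|_{e^\perp}=C|_{e^\perp},\qquad(\pi'_eC)^{-1}|_{e^\perp}=C^{-1}|_{e^\perp}.
\end{equation}

\begin{lemma}\label{lem:span}
Let $X\in\Sigma$. If two axes $e$ give non-zero, non-parallel vectors $v_e$, then the velocities at $X$ of the three coordinate rotations and of the four corresponding maps \eqref{eq:twins} are linearly independent. If three axes give non-zero, pairwise non-parallel vectors $v_e$, then the velocities of the rotations and of the six maps \eqref{eq:twins} span the trace-free matrices.
\end{lemma}

\begin{proof}
The rotations supply the skew matrices, so only symmetric parts matter. The velocities of \eqref{eq:twins} are
\[
2\Big(\frac q{|q|^2}-p\Big)\otimes q,\qquad2p\otimes\Big(q-\frac p{|p|^2}\Big).
\]
If $v_e\neq0$, then $p$ and $q$ are neither parallel nor orthogonal, and they span the plane $w^\perp$, where $w=Xv_e$. The symmetric parts of both velocities lie in the two-dimensional space
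\[
P_w=\{S=S^T:\ \operatorname{tr}S=0,\ Sw=0\}.
\]
As quadratic forms on $w^\perp$, the first vanishes exactly on the lines parallel and orthogonal to $q$, and the second exactly on those parallel and orthogonal to $p$. They are therefore a basis of $P_w$. Since $P_w\cap P_{w'}=\{0\}$ for non-parallel $w,w'$, the first assertion follows.

For the second, let $S$ be symmetric, trace-free and orthogonal to all three spaces $P_w$. On each of the three distinct planes $w^\perp$, the form $S$ is a multiple of the identity. The multiples have a common value $\mu$, because any two of the planes share a line. A quadratic form vanishing on three distinct planes is zero, so $S=\mu\Id$ and hence $S=0$.
\end{proof}

\begin{lemma}\label{lem:axes}
If $X\in\Sigma$ is not tetragonal, then three of the nine half-turns in $\mathcal P^{24}$ give non-zero, pairwise non-parallel vectors $v_e$.
\end{lemma}

\begin{proof}
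Suppose that every non-zero $v_e$ is parallel to one of two non-parallel vectors $v,v'$. Note that $v_e=0$ exactly when $e$ is an eigenvector of $C$. If $0\neq v_e\parallel v$, then $e$ is orthogonal to both $v$ and $Cv$, so there is at most one such axis unless $v$ is an eigenvector.

First let $C$ have three distinct eigenvalues. A plane contains at most four of the nine axes, and the plane orthogonal to one eigendirection contains the other two. If both $v$ and $v'$ are eigenvectors, then all axes lie in $v^\perp\cup v'^\perp$, so there are at most $8$. If just one is, there are at most $4+1+1$, and if neither is, at most $3+1+1$. Each case is impossible.

Thus $C=\alpha\Id+\beta u\otimes u$, where $\beta\neq0$ and $u\neq0$ because $C\neq\Id$. Then $v_e=\beta(u\cdot e)\,e\wedge u$, and we may take $v,v'$ orthogonal to $u$. The cubic form $(u\cdot x)(v\cdot x)(v'\cdot x)$ now vanishes on all nine axes. A cubic form vanishing at all $e_i$ and $e_i\pm e_j$ is a multiple of $x_1x_2x_3$. Hence $u$ is parallel to a coordinate axis and $X$ is tetragonal, a contradiction.
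\end{proof}

At tetragonal points the twins do not suffice, and we need some global information. The diagonalization by half-turns in the next proof is due to Bhattacharya~\cite{bhattacharya92}. Koumatos and Ball~\cite{kb13} combined it with the three-well theorem of~\cite{dk03} to find interior points of the hull for cubic austenite.

\begin{lemma}\label{lem:structure}
Let $K\subset\Sigma$ be non-empty and compact, with $K=\SO\,K\,\mathcal P^{24}$ and $K\neq\SO$. Then $O$ is connected, $\Id\in O$ and $\overline O=W$. Moreover, every point of $W\setminus K$ is regular.
\end{lemma}

\begin{proof}
Let $S$ be either $W$ or $O$. We first claim that
\begin{equation}\label{eq:exchange}
\diag(\alpha,\beta,\gamma)\in\widehat S\quad\Longrightarrow\quad\diag(\alpha\beta/s,s,\gamma)\in\widehat S\ \text{ for all $s$ between $\alpha$ and $\beta$}.
\end{equation}
Indeed, a twin with axis parallel to $e_1+e_2$ gives a path in $\widehat S$ from $\diag(\alpha,\beta,\gamma)$ to $\diag(\beta,\alpha,\gamma)$, along which $e_3$ is an eigenvector with eigenvalue $\gamma$. By \eqref{eq:midpoints}, $\pi_{e_1}$ turns this into a path of diagonal matrices in $\widehat S$ with the same endpoints and with third entry $\gamma$. This proves \eqref{eq:exchange}, and the same holds for any other pair of entries.

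By Lemmas~\ref{lem:moves}(i), \ref{lem:span} and~\ref{lem:axes}, all non-tetragonal points of $W$ are regular, and so belong to $\overline O$. By \eqref{eq:exchange}, each tetragonal point of $W\setminus\SO$ is a limit of non-tetragonal points of $W$. Thus $W\setminus\SO\subset\overline O$, and in particular $O\neq\emptyset$.

Any $C\in\widehat O$ is joined by a path in $\widehat O$ to the diagonal matrix $\pi_{e_2}\pi_{e_1}C$. The product of its entries is one, so $1$ lies between two of them. By \eqref{eq:exchange} we can move one entry to $1$, and then the other two. Hence $\widehat O$ is path-connected and contains $\Id$. Since $\SO$ is connected, the first three assertions follow.

It remains to consider a tetragonal point $X_0\in W\setminus O$ which is not regular, and to show that $X_0\in K$. By symmetry we may assume that
\[
C_0=X_0^TX_0=\diag(b^{-2},b,b),\qquad b\neq1 .
\]
We claim that
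\begin{equation}\label{eq:nonsingular}
\det(Z-C_0)\neq0\qquad\text{for all }Z\in\widehat O .
\end{equation}
Otherwise $X_0^{-T}ZX_0^{-1}$ has determinant one and an eigenvalue one, and it differs from $\Id$ because $X_0\notin O$. Its middle eigenvalue is then one. By~\cite[Proposition 4]{bj87}, this implies that $X_0$ is rank-one connected to a point of $\SO\sqrt Z\subset O$. So $X_0$ would be regular by Lemma~\ref{lem:moves}(ii).

Choose $\sigma=\pm1$ so that $\beta=b^\sigma>1$, and let $B(Z)$ be the restriction of the form $Z^\sigma$ to $e_1^\perp$. For $Z\in\widehat O$, the number $\beta$ is not an eigenvalue of $B(Z)$. For if it were, then by \eqref{eq:midpoints} one of $\pi_{e_1}Z,\pi'_{e_1}Z\in\widehat O$ would have an eigenvector in $e_1^\perp$ with eigenvalue $b$, contrary to \eqref{eq:nonsingular}. Since $\widehat O$ is connected and contains $\Id$, it follows that $B(Z)<\beta\Id$ on $\widehat O$. Using $\overline O=W$ and cubic symmetry, we obtain
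\begin{equation}\label{eq:blocks}
\beta\Id-Z^\sigma\geq0\quad\text{on each coordinate plane, for all }Z\in\widehat W .
\end{equation}
On $\Sigma$, the function $\det B(X^TX)$ equals $|(\cof X)e_1|^2$ if $\sigma=1$ and $|Xe_1|^2$ if $\sigma=-1$. It is thus rank-one convex, and its value at $X_0$ is $\beta^2$. Hence some $Z\in\widehat K$ has $\det B(Z)\geq\beta^2$, and \eqref{eq:blocks} forces $B(Z)=\beta\Id$. Applying \eqref{eq:blocks} to the other two coordinate planes gives $(Z^\sigma)_{12}=(Z^\sigma)_{13}=0$. Since $\det Z=1$, we conclude that $Z=C_0$, that is, $X_0\in K$.
\end{proof}

We can now treat all sets with cubic symmetry. In the statement, relative interiors are taken in $\{\det F=\Delta\}$.

\begin{theorem}\label{thm:cubic}
Let $\Delta>0$, and let $K\subset\{\det F=\Delta\}$ be a non-empty compact set with $K=\SO\,K\,\mathcal P^{24}$ and $K\neq\Delta^{1/3}\SO$. Then every $F\in\rint K^{rc}$ is attainable for $K$. The set $\rint K^{rc}$ contains $\Delta^{1/3}\Id$ and is dense in $K^{rc}$.
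\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:structure} and Theorem~\ref{thm:criterion} to $\Delta^{-1/3}K$.
\end{proof}

The theorem applies to the wells \eqref{eq:wells} with $\mathcal P=\mathcal P^{24}$ whenever $U$ is not a multiple of $\Id$. It has the following consequence for polycrystals, whose compatibility is studied in~\cite{bg26}.

\begin{corollary}\label{cor:poly}
For $K$ as in Theorem~\textnormal{\ref{thm:cubic}} there is $\epsilon>0$ with the following property. Let $\Omega$ be covered, up to a null set, by countably many disjoint open grains $\Omega_k\subset\Omega$ with arbitrary orientations $Q_k\in\SO$. If $\det F=\Delta$ and $|F-\Delta^{1/3}\Id|<\epsilon$, then there is a Lipschitz map $y$ with $y=Fx$ on $\partial\Omega$ and $Dy\in KQ_k$ a.e.~in $\Omega_k$ for every $k$.
\end{corollary}

\begin{proof}
Choose $\epsilon$ so that all such $F$ lie in $\rint K^{rc}$. Then so do the matrices $Q_kFQ_k^T$, and hence $F$ is attainable for $Q_k^TKQ_k=KQ_k$. Insert a solution in each grain.
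\end{proof}

\begin{remark}
(i) If $\Delta=1$, then $F=\Id$ is attainable. Thus, in every volume-preserving transformation with cubic austenite, a region of any shape can transform without straining the surrounding austenite. In the sense of minimizing sequences, this is Bhattacharya's theorem on self-accommodation~\cite{bhattacharya92}.

(ii) The set $\rint K^{rc}$ cannot be replaced by $K^{rc}$. For the tetragonal wells, the average gradient of a non-trivial simple laminate is not attainable~\cite{bj92}.
\end{remark}

We turn to Ericksen's model. The key point is that $\mathrm{SL}(3,\Z)$ contains $\mathcal P^{24}$. In lattice coordinates Theorem~\ref{thm:cubic} is therefore available for every crystal, whatever its point group.

\begin{theorem}\label{thm:lattice}
Let $\varphi:\{\det F>0\}\to\R$ be continuous and satisfy \eqref{eq:lattice} and \eqref{eq:growth}. Let $\Omega\subset\R^3$ be a smooth bounded connected open set, and let $y_0\in C^\infty(\overline\Omega,\R^3)$ with $\det Dy_0>0$ in $\overline\Omega$. Then $I$ attains its infimum on
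\[
\{y\in W^{1,3}(\Omega,\R^3):\ \det Dy>0\text{ a.e.},\ y=y_0\text{ on }\partial\Omega\}
\]
at a Lipschitz map.
\end{theorem}

\begin{proof}
Every admissible $y$ has the same mean Jacobian $J=|\Omega|^{-1}\int_\Omega\det Dy_0\,dx$. By Mahler's compactness theorem~\cite{mahler46}, each set $\{\det F+1/m(F)\leq c\}$ is compact modulo $\mathrm{SL}(3,\Z)$. In view of \eqref{eq:growth}, $\varphi$ is bounded below. Let $\ell$ be an affine function supporting, at $J$, the convex envelope of $s\mapsto\inf\{\varphi(F):\det F=s\}$ on $(0,\infty)$. As in~\cite{ck88,fonseca88},
\begin{equation}\label{eq:lower}
I(y)\geq\int_\Omega\ell(\det Dy)\,dx=|\Omega|\,\ell(J)
\end{equation}
for all admissible $y$. We construct a map for which equality holds.

The function $\chi(F)=(\varphi(F)-\ell(\det F))/(1+\det F)$ is non-negative, and its sublevel sets are compact modulo $\mathrm{SL}(3,\Z)$. Suppose that, for one choice of sign, it has no zero with $\pm(\det F-J)\geq0$. Then, for some $\delta>0$, we have $\chi\geq\delta$ wherever $\pm(\det F-J)\geq-\delta$. For small $\epsilon>0$ the function $\ell(s)+\epsilon(\delta\pm(s-J))$ is then an affine minorant with a larger value at $J$, which is impossible. Hence there are $A_1,A_2$ with
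\[
\varphi(A_i)=\ell(J_i),\qquad J_i=\det A_i,\qquad J_1\leq J\leq J_2 .
\]

Fix $i\in\{1,2\}$. For integers $n\geq2$, and with the Frobenius norm, let
\[
K_{i,n}=\SO\,A_i\,\{M\in\mathrm{SL}(3,\Z):|M|\leq n\}.
\]
On these sets $\varphi(F)=\ell(\det F)$, and for large $n$ they satisfy the hypotheses of Theorem~\ref{thm:cubic}. The increasing union $G_i=\bigcup_n\rint K_{i,n}^{rc}$ is therefore non-empty. Consider an elementary shear $E(t)=\Id+te_j\otimes e_k$, $j\neq k$, and an integer $l\geq|t|$. For each $n$ there is $n'$ with $K_{i,n}E(\pm l)\subset K_{i,n'}$. The same inclusions hold for the hulls, and lamination convexity gives $K_{i,n}^{rc}E(t)\subset K_{i,n'}^{rc}$. Thus $G_iE(t)\subset G_i$. Since elementary shears generate $\Sigma$, we obtain $G_i=\{\det F=J_i\}$. By Theorem~\ref{thm:cubic}, all points of any given compact subset of $\{\det F=J_i\}$ are attainable for a single set $K_{i,n}$.

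By the theorem of Dacorogna and Moser~\cite[Theorem 1]{dmoser90}, there is a $C^{2,\alpha}$ diffeomorphism $\psi$ of $\overline\Omega$, equal to the identity on $\partial\Omega$, with $\det Dy_0(\psi)\det D\psi=J$. Applying Theorem~\ref{thm:ms}(b) to $J^{-1/3}y_0\circ\psi$ and scaling back, we find a piecewise affine $y_1$ with $y_1=y_0$ on $\partial\Omega$, whose gradient lies in a compact subset of $\{\det F=J\}$.

If $J\in\{J_1,J_2\}$, put $y_2=y_1$. Otherwise write $J=\lambda J_1+3\mu J_2$ with $\lambda,\mu>0$ and $\lambda+3\mu=1$. In a tetrahedron $T$, consider the points $P$ and $P'$ with barycentric coordinates
\[
(\lambda,\mu,\mu,\mu)\qquad\text{and}\qquad J^{-1}(\lambda J_1,\mu J_2,\mu J_2,\mu J_2).
\]
Let $z:T\to T$ fix the vertices, send $P$ to $P'$, and be affine on the four tetrahedra into which $P$ divides $T$. Then $z$ is the identity on $\partial T$, and its Jacobian takes only the values $J_1/J$ and $J_2/J$. Exhaust each affine piece of $y_1$ by disjoint homothetic copies of $T$, and in each copy compose $y_1$ with the rescaled map $z$. This defines $y_2$.

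In either case $y_2$ is piecewise affine, with bounded gradient and $\det Dy_2\in\{J_1,J_2\}$. For one sufficiently large $n$, we may replace it on each piece by a map with the same boundary values and with gradient in $K_{1,n}$ or $K_{2,n}$. The resulting Lipschitz map gives equality in \eqref{eq:lower}.
\end{proof}

Finally we return to martensite and allow austenite of any symmetry.

\begin{theorem}\label{thm:dichotomy}
Let $\mathcal P\subset\SO$ be a finite group generated by half-turns, and let $K$ be given by \eqref{eq:wells}, normalized so that $\det U=1$.
\begin{itemize}
\item[(i)] If $U_1^2v=\dots=U_N^2v$ for some $v\neq0$, then $\rint K^{qc}=\emptyset$ and every solution of \eqref{eq:inclusion} equals $Fx$. In particular, no $F\notin K$ is attainable.
\item[(ii)] If there is no such $v$, then there is an open subset of $\Sigma$ which consists of attainable matrices and contains $K$ in its closure.
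\end{itemize}
\end{theorem}

\begin{proof}
(i) This is the plane strain argument of Ball and James~\cite{bj91}. Put $z=U_1^2v$. Every $X\in K$ satisfies $Xv=(\cof X)z$ and $\det X=1$. These relations are affine in the minors of $X$. They therefore hold on $K^{qc}$, and also for the matrix $F$ whenever \eqref{eq:inclusion} has a solution $y$. They imply $|Xv|^2=v\cdot z$, so $\rint K^{qc}=\emptyset$. Moreover $(Dy)v$ has, almost everywhere, the same length as its mean $Fv$, and hence equals $Fv$. The map $y-Fx$, extended by zero, is then constant on lines parallel to $v$, and so vanishes.

(ii) We first show that two half-turns of $\mathcal P$ give non-zero, non-parallel vectors $v_e$ at $U$. For any symmetric $C$,
\[
R_eCR_e-C=-2(e\otimes a+a\otimes e),\qquad a=Ce-(e\cdot Ce)e .
\]
This difference is zero if $v_e=0$, and otherwise has kernel $\R v_e$. There is more than one variant, so some $v_e$ is non-zero at $U$. Suppose that all non-zero $v_e$ at $U$ span the same line. By symmetry, each variant then determines a single line. Two distinct variants related by a half-turn determine the same line, namely the kernel of the difference of their squares. As half-turns generate $\mathcal P$, the line is common to all variants, and it provides a vector $v$ as in (i). This is a contradiction.

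Let $e,e'$ be two axes as above. There is a third half-turn in $\mathcal P$, with axis $e''=e\wedge e'$ if $e\perp e'$, and $e''=R_ee'$ otherwise. Let $\mathcal E$ be the set of $X\in\Sigma$ for which one of
\[
e,\quad e',\quad e'',\quad e\wedge e',\quad e\wedge e'',\quad e'\wedge e''
\]
is an eigenvector of $X^TX$. By polar decomposition, $\mathcal E$ is a finite union of six-dimensional submanifolds. If $v_e$ and $v_{e'}$ are non-zero and parallel, then $v_e$ and $Cv_e$ are orthogonal to both $e$ and $e'$, so $e\wedge e'$ is an eigenvector. The same applies to the other two pairs. Hence, outside $\mathcal E$, the three axes give non-zero, pairwise non-parallel vectors.

Write $W(X)=(\SO\,X\,\mathcal P)^{rc}$. We claim that each open neighbourhood $V$ of $U$ contains a non-empty open set $B$ such that
\begin{equation}\label{eq:stable}
B\subset W(X)\qquad\text{for all $X\in\Sigma$ sufficiently near $U$}.
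\end{equation}
Let $\Psi_1(X,s)$, $s\in\R^7$, be the composition of the three coordinate rotations and the four maps \eqref{eq:twins} for $e,e'$. By Lemma~\ref{lem:span}, $\Psi_1(U,\cdot)$ is an immersion near $0$. We can thus choose $s^0\in(0,1)^7$ with $X_1=\Psi_1(U,s^0)\in V\setminus\mathcal E$. By the same lemma, eight of the rotations and twins have independent velocities at $X_1$. Let $\Psi_2(X,t)$ be their composition. Choose $t^0\in(0,1)^8$ so small that $Y=\Psi_2(X_1,t^0)\in V$ and $\partial_t\Psi_2(X_1,t^0)$ is invertible. By the implicit function theorem, for all $X$ near $U$ and all $Y'$ in a fixed neighbourhood $B\subset V$ of $Y$, the equation
\[
\Psi_2(\Psi_1(X,s^0),t)=Y'
\]
has a solution $t\in(0,1)^8$. Each map in this composition preserves $W(X)$, which proves \eqref{eq:stable}.

Applying the claim repeatedly, we obtain non-empty open sets $B_j\subset B(U,1/j)$ with $B_j\subset W(X)$ for every $X\in B_{j+1}$. The sets $V_j=\SO\,B_j\,\mathcal P$ form an in-approximation of $K$, as does every tail of this sequence. By Theorem~\ref{thm:ms}(c), the set $\bigcup_jV_j$ has the required properties.
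\end{proof}

\begin{example}
Consider a tetragonal-to-monoclinic transformation with four-fold axis $e_3$, and put $C=U^2$. If the monoclinic axis is $e_3$, then (i) holds with $v=e_3$. If it is $e_2$, then $C_{12}=C_{23}=0\neq C_{13}$, and
\[
e_3\wedge Ce_3=(0,C_{13},0),\qquad(e_1+e_2)\wedge C(e_1+e_2)=(C_{13},-C_{13},C_{22}-C_{11}).
\]
A vector $v$ as in (i) would have to be parallel to both, so (ii) holds. Both transformations have four variants, but only the second admits non-affine stress-free deformations with affine boundary values.
\end{example}

\section{Concluding remarks}

For Ericksen's model with the growth condition \eqref{eq:growth}, Theorem~\ref{thm:lattice} answers the attainment question for all smooth orientation-preserving displacement data. For martensite the answer is not complete. Theorem~\ref{thm:cubic} does not classify the data on the relative boundary of $K^{rc}$, and it says nothing about $K^{qc}\setminus K^{rc}$. The proof of Lemma~\ref{lem:structure} applies equally to $K^{qc}$, since it uses only invariance, lamination convexity and two polyconvex functions. What is missing for $K^{qc}$ is a substitute for the local maximum principle. For non-cubic austenite, Theorem~\ref{thm:dichotomy} gives an open set of attainable data, but we have not shown that it is all of $\rint K^{rc}$.

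Lastly, our minimizers are only known to be Lipschitz, and the category argument gives no bound on the area of their interfaces. We have not addressed which of them, if any, are selected when a small interfacial energy is added.

\end{document}
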